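# The Dirichlet spectrum of the p-Laplacian can contain an interval

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $p\ne2$ and every $n>p+1$ we construct a bounded domain in $\mathbb R^n$ on which the Dirichlet $p$-Laplacian has a Cantor set of eigenvalues. If $n$ is large in terms of $p$, the eigenvalues can fill an interval. On a disconnected bounded open set they can fill a half-line.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be bounded and open, and let $1<p<\infty$. The spectrum $\sigma_p(\Omega)$ is the set of $\lambda$ for which
$$-\Delta_pu=\lambda|u|^{p-2}u,\qquad u\in W^{1,p}_0(\Omega),$$
has a nonzero weak solution. It is closed and contains the Ljusternik–Schnirelman (LS) sequence. Its minimum $\lambda_1$ is isolated whenever it is simple [Lin, FMZ]. For $p\neq2$ and $n\ge2$ it is a long-standing problem whether the spectrum must be discrete, or even countable. The question goes back to [FNSS], is posed in [Lin], and is recorded as open in [Bo].

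The best previous results are the following.

* Bobkov [Bo] found a non-LS eigenvalue on planar rectangles close to a square, for $p>2$ close to $2$.
* Binding and Rynne [BR] obtained any finite number of non-LS eigenvalues for periodic and Neumann problems with a weight or a potential.
* Brasco and Franzina [BF] obtained a non-discrete spectrum on disconnected sets for a different problem, with right-hand side $|u|^{q-2}u$ and $q<p$.
* In the opposite direction, Colbrook [Co] proved that the $p$-spectrum of every finite graph is finite.

We answer both questions negatively, for every $p\ne2$, with no weight or potential.

**Theorem 1.** *Let $1<p<\infty$, $p\ne2$, and $\varepsilon_0>0$.*

1. *For every $n>p+1$ there is a bounded connected open set $\Omega\subset\mathbb R^n$ such that $\sigma_p(\Omega)\cap[\lambda_1,(1+\varepsilon_0)\lambda_1]$ contains a Cantor set.*
2. *There is $n_0(p)$ such that, for $n\ge n_0(p)$, "a Cantor set" can be replaced by "a nondegenerate interval".*
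3. *For $n\ge n_0(p)$ there is a bounded open set $\Omega\subset\mathbb R^n$ with $\sigma_p(\Omega)\supset[(1+\varepsilon_0)\lambda_1,\infty)$.*

In particular, for every $p\ne2$ there can be uncountably many non-LS eigenvalues. Our domains are rough. The theorem does not cover smooth domains or dimensions $n\le p+1$.

**Method.** Fusco, Mukherjee and Zhang [FMZ] study the energy landscape on the $L^p$-sphere of a rough set. They use two principles: descent can stop only at an eigenfunction, and energy barriers are stable under $\gamma_p$-convergence of sets. They apply these below $\lambda_2$, where nothing can trap the descent. We too use such stability, but to build traps, first with a potential and then, by $\gamma_p$-approximation, in a genuine open set. Our barriers are hyperplanes, so direct minimisation suffices.

We attach infinitely many small two-state "switches" to a pair of cubes. In each switch, thin tubes simulate a forcing term $f$. The two states come from nonuniqueness for $-\Delta_pv=\lambda|v|^{p-2}v+f$ with $0<\lambda<\lambda_1$, a phenomenon found in [DEM] for $p>2$ and in [FHTT] for $p<2$. The energy jumps of the switches add up to fill an interval, in the spirit of Whitney's example [W].

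## 2. Notation and standard tools

From now on $1<p<n-1$ and $p\ne2$. Constants $c,C>0$ depend only on $n$ and $p$. For scalars or vectors put
$$A(a)=|a|^{p-2}a,\qquad \Phi(a,b)=|a+b|^p-|a|^p-pA(a)\cdot b\asymp(|a|+|b|)^{p-2}|b|^2 .$$
Put $I_\lambda(u)=\int(|\nabla u|^p-\lambda|u|^p)$ and $p'=p/(p-1)$. We use the following facts, with some $\beta=\beta(n,p)\in(0,1)$.

**(T1)** For $-\Delta_pu+WA(u)=0$ with $W$ bounded, nonnegative solutions satisfy Harnack's inequality. Nonnegative subsolutions satisfy the local $L^\tau$–$L^\infty$ bound for every $\tau>0$ [Tr]. The functions $|u|$ and $u^\pm$, extended by zero across a Dirichlet boundary, are subsolutions. If $W\ge0$, the comparison principle and Hopf's barrier argument apply.

**(T2)** Bounded solutions of $-\Delta_pu=f\in L^\infty$ satisfy $C^{1,\beta}$ estimates in the interior and up to smooth boundary pieces on which they vanish [To, Lie].

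**(T3)** Suppose $w\ge0$ and $-\Delta_pw\le w^{p-1}$ in $B_1$. If $w$ vanishes on a fixed fraction of $B_\varrho$ for all $\varrho\in[\varepsilon,1]$, then $\sup_{B_\varepsilon}w\le C\varepsilon^\beta\sup_{B_1}w$. This is the usual iteration of the weak Harnack inequality [Tr].

**(T4)** (Cioranescu–Murat homogenisation; see [AB] for $1<p<n$.) Let $V=\sum V_i1_{O_i}$, with finitely many disjoint bounded open sets $O_i$ and constants $V_i>0$. From each cube of the grid $m^{-1}\mathbb Z^n$ contained in $O_i$, remove a concentric closed ball of $p$-capacity $V_im^{-n}$. If $u_m\rightharpoonup u$ in $W^{1,p}$ and $u_m$ vanishes on these balls, then
$$\liminf\int|\nabla u_m|^p\ge\int(|\nabla u|^p+V|u|^p).$$
For Lipschitz $u$, the right side is attained as a limit along such a sequence with $u_m=u$ outside $\bigcup O_i$.

## 3. Switches and the proof of Theorem 1

Write $x=(x',x_n)$, and let
$$\iota x=(-x_1,x_2,\dots,x_{n-1},-x_n),\qquad D=(-1,1)^{n-1}\times(1,3),\qquad\lambda_D=\lambda_1(D).$$
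A function is *odd* if $u\circ\iota=-u$. A *site* is a point $y=(y',1)$ with $y_1=0$ and $|y'|\le1/8$. Let $h=x_n-1$. Let $B_r^+(y)$ and $S_r(y)$ be the upper half-ball and upper half-sphere. Let $\mathcal G_r$ be the set of functions $g$ on $S_r(y)$ that vanish on the equator and satisfy
$$g\ge rh,\qquad \operatorname{Lip}g\le r^{-2}.$$
An exponent $K=K(p)>6p$, **independent of $n$**, is fixed in §4.2. For small $r$ put
$$s=r^K,\qquad d=s^{(n+1)/(n-1-p)},\qquad\delta=e^{-1/d}.$$

**Proposition 2 (the switch).** *Let $r$ be small in terms of $n,p$. Let $y$ be a site, $\lambda_0\in[\lambda_D/2,2\lambda_D]$, and $\gamma\in[e^{-d^{-3}},e^{-d^{-2}}]$. There are a connected $\iota$-invariant open set $\Sigma\subset\{|x'-y'|<6r\}$ and a functional $\ell(v)=\int_\Sigma\omega v$, with $\omega$ bounded and supported in $\{|x_n|<1/2\}$, such that the following hold.*

*(a) The set $\Sigma\cap\{x_n>1\}$ is $B_r^+(y)$ minus finitely many disjoint closed balls contained in $B^+_{\delta r}(y)$. On $\Sigma\cap\{1/2<x_n\le1\}$ we have $|x'-y'|<\delta r/4+1-x_n$.*

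*(b) Let $g\in\mathcal G_r$ and $|\lambda-\lambda_0|\le d^4$. Consider odd functions on $\Sigma$ that equal $g$ on $S_r(y)$ and vanish on $\partial\Sigma\setminus(S_r(y)\cup\iota S_r(y))$, in the Sobolev sense. Let $e_*,e_+,e_0$ be the minima of $I_\lambda$ in this class with no constraint, with $\ell\ge0$, and with $\ell=0$, respectively. Then*
$$r^{3p}\gamma\le e_+-e_*\le r^{-3p}\gamma,\qquad e_0>e_+ .$$

We prove this in §4. By (a) and Poincaré's inequality, the functions in (b) satisfy
$$\|v\|_{L^p(\Sigma)}\le Cr\|\nabla v\|_{L^p(\Sigma)}.\tag{1}$$

### 3.1. Attaching switches

Let $r_j=2^{-j^2}$ for $j\ge j_0$, where $j_0$ is large, and let $d_j,\delta_j$ be the corresponding parameters. *Generation $j$* is a family of switches of size $r_j$, with $20r_j$-separated sites such that
$$y'\in\{0\}\times[2^{-j},\tfrac32 2^{-j}]^{n-2}.$$
There is room for at least $r_j^{-(n-2)/2}$ such switches, and for at most $r_j^{-n}$. Note that
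$$\tau_j:=\sum_{i\ge j}r_i^{-n}\delta_i^{n-p}=o(d_j^4).$$

Form $\Omega$ from $D\cup\iota D$ by removing the balls in (a) and their mirror images, and adding all the switches $\Sigma_k$. This set is bounded and open. It is connected if at least one switch is present.

For a finite set $\mathcal S$ of switches define
$$\Lambda(\mathcal S)=\min\Big\{\int|\nabla u|^p:\ u\in W^{1,p}_0(\Omega)\text{ odd},\ \|u\|_p=1,\ \int_Du\ge0,\ \ell_k(u)\ge0\ \ (k\in\mathcal S)\Big\}.$$

**Lemma 3.** *As $j_0\to\infty$, both $\Lambda(\mathcal S)$ and $\lambda_1(\Omega)$ tend to $\lambda_D$, uniformly in the choice of switches and of $\mathcal S$. For large $j_0$, every minimiser $u$ satisfies $\int_Du\ge c$, and $|u|\le C$ on $\{x_n\ge3/4\}$. Its trace on the half-sphere of every switch lies in the corresponding class $\mathcal G_r$.*

*Proof.* Cut off the first eigenfunction of $D$ near the balls $B_{\delta r}(y)$, whose total capacity is $O(\tau_{j_0})$, and extend it oddly. This gives $\lambda_1(\Omega)\le\Lambda(\mathcal S)\le\lambda_D+o(1)$.

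Weak limits of minimisers vanish a.e. outside $D\cup\iota D$, so they belong to $W^{1,p}_0(D\cup\iota D)$. This proves both limits. It also shows that $u|_D$ converges in $L^p$ to a positive first eigenfunction of $D$. Thus $\int_Du\ge c$, and $u$ solves the eigenvalue equation with $\lambda=\Lambda(\mathcal S)$ in $\Omega\cap\{|x_n|>1/2\}$. By (T1) and (T2), $|u|\le C$ on $\{x_n\ge3/4\}$, and $u\ge c$ on
$$D_0=\{|x'|\le1/2,\ 1/16\le h\le1\}.$$

We prove the trace assertion by induction on the generation $j$. Let $D_j$ be $D$ minus the balls $\overline B_r(y)$ of earlier generations and the balls $\overline B_{\delta r}(y)$ of generations $\ge j$. By induction, (a) and (T3), we have $u^-\le m:=C\delta_j^\beta$ on $\partial D_j$. Also $u^-=0$ on $D_0$, and $\lambda$ is uniformly smaller than $\lambda_1(D\setminus D_0)$. Testing with $(u^--m)^+$ in $D_j$ bounds the $L^p$ norm of this function by $Cm$. By (T1), $m_1:=\sup_{D_j}u^-\le C\delta_j^\beta$.

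The function $\hat u=u+2m_1$ satisfies $|u|\le\hat u$ in $D_j$. Hence $-\Delta_p\hat u+2\lambda_D\hat u^{p-1}\ge0$ there.

Fix a site $y$ of generation $j$ and put $r=r_j$. The ball of radius $1/4$ centred at $y+(2r+1/4)e_n$ lies in $D_j$. Indeed, a site of generation $i<j$ is at distance at least $2^{-i}/4$ from $y$, and $r_i\ll4^{-i}$. The concentric ball of radius $1/8$ lies in $D_0$. Hopf's barrier therefore gives $\hat u(y+3re_n)\ge cr$. Harnack's inequality and Hopf's barrier at scale $r$ then give $\hat u\ge ch$ on $B_{2r}^+(y)\setminus B_{r/2}(y)$.

On this half-annulus, (T2) gives $|\nabla u|\le C/r$ and $[u/h]_{C^\beta}\le Cr^{-1-\beta}$. At heights $h>\sqrt{m_1}$ we have $u/h\ge c-2\sqrt{m_1}$. Since $m_1$ is smaller than every power of $r$, it follows that $u\ge ch/2$ on all of $S_r(y)$. So the trace lies in $\mathcal G_r$. ∎

For a switch $k$ with parameters $r,d,\gamma,\lambda_0$, write
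$$a_k=r^{4p}\gamma,\qquad b_k=r^{-4p}\gamma,\qquad\mu_k=d^4,\qquad\lambda^{(k)}=\lambda_0 .$$

**Lemma 4.**

*(a) If $|\Lambda(\mathcal S)-\lambda^{(k)}|\le\mu_k$ for all $k\in\mathcal S$, then $\Lambda(\mathcal S)\in\sigma_p(\Omega)$.*

*(b) If $k\notin\mathcal S$ and $|\Lambda(\mathcal S)-\lambda^{(k)}|\le\mu_k/2$, then $a_k\le\Lambda(\mathcal S\cup\{k\})-\Lambda(\mathcal S)\le b_k$.*

*(c) If $\mathcal S$ involves only generations $<j$, then omitting all generations $\ge j$ from the construction changes $\Lambda(\mathcal S)$ by at most $C\tau_j$.*

*Proof.* Let $u$ be a minimiser and $\lambda$ the minimum value. Then $I_\lambda(u)=0$, and $I_\lambda\ge0$ on the cone of odd functions satisfying the inequality constraints.

If $|\lambda-\lambda^{(k)}|\le\mu_k$, Lemma 3 lets us apply Proposition 2 to the trace of $u$ on switch $k$. Replace $u$ in $\Sigma_k$ by a minimiser for $e_*$ or $e_+$. By (1), this changes $u$ by $O(r)$ in $L^p$. It preserves $\int_Du>0$ and the constraints of all other switches.

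(a) If $\ell_k(u)=0$ for some $k\in\mathcal S$, the $e_+$ replacement has $I_\lambda\le e_+-e_0<0$, which is impossible. So no inequality constraint is active, and the equation holds against odd test functions. Against even test functions both sides vanish by symmetry.

(b) Apply the $e_+$ replacement to a minimiser for $\mathcal S$. It shows that the increment is at most $2r^{-3p}\gamma\le b_k\le\mu_k/2$. We may therefore apply the $e_*$ replacement to a minimiser for $\mathcal S\cup\{k\}$. It shows that the increment is at least $r^{3p}\gamma/2\ge a_k$.

(c) Take a minimiser in either domain. Cut it off on the balls $B_{\delta r}(y)$ of generations $\ge j$ and on their mirror images. By boundedness and Caccioppoli's inequality, $I_\lambda$ increases by at most $C\tau_j$. Discard the parts lying in these switches with $|x_n|<1$, which have $I_\lambda\ge0$ by Poincaré's inequality. The result has norm at least $c$, and after normalisation it is admissible in both domains. ∎

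### 3.2. Proof of Theorem 1

**Part 1.** Generation $j$ has one switch for each binary word $w$ of length $j-j_0$, with $\gamma=e^{-d_j^{-2}}$. Let $\mathcal S(w)$ consist of the switches indexed by those proper prefixes of $w$ that are followed in $w$ by the digit $1$. For the switch $w$, choose $\lambda_0$ to be $\Lambda(\mathcal S(w))$ computed in the domain that has only the generations $<j$.

By Lemma 4(c), in the final domain $|\Lambda(\mathcal S(w))-\lambda_0|\le d_j^4/2$. Appending $0$ to $w$ leaves $\Lambda$ unchanged. By Lemma 4(b), appending $1$ increases it by an amount in $[a_j,b_j]$, where we now index $a,b$ by generation. For large $j_0$,
$$\sum_{i\ge j}b_i\le d_j^4/2,\qquad\sum_{i>j}b_i<a_j .$$
By the first inequality and Lemma 4(a), every $\Lambda(\mathcal S(w))$ is an eigenvalue. By the second, taking limits along infinite words defines a continuous injection $\{0,1\}^{\mathbb N}\to\mathbb R$. Its image lies in the closed set $\sigma_p(\Omega)$.

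**Part 2.** Let $n\ge n_0(p):=36K+3$. Then $n\ge2p+3$, so $d\ge s^2=r^{2K}$.

Assign each integer *level* $k$ with $d_j^{-4}\le k<d_{j+1}^{-4}$ to generation $j$. Then $k\le d_j^{-5}$, so $\gamma_k=e^{-\sqrt k}$ is allowed in Proposition 2. For each such level, install one switch with $\gamma=\gamma_k$ for every $\lambda_0$ in a $d_j^4/2$-net of $[\lambda_D/2,2\lambda_D]$. Generation $j$ needs at most $Cd_j^{-9}\le Cr_j^{-18K}$ switches, so they fit.

Now index $a,b,\mu$ by level. For large $j_0$,
$$\sum_{i\ge k}b_i\le\mu_k/2,\qquad b_k\le\sum_{i>k}a_i.\tag{2}$$
The first inequality follows from $b_i\le ie^{-\sqrt i}$ and $\mu_k\ge1/k$. For the second, the levels $k<i\le k+\sqrt k$ have $\gamma_i\ge\gamma_k/e$ and size at least $r_j^2$. They contribute at least
$$c\sqrt k\,r_j^{8p}\gamma_k\ge c\,r_j^{8p-2K}\gamma_k\ge b_k,$$
because $K>6p$.

Fix $\lambda\in[\Lambda(\emptyset),\Lambda(\emptyset)+\sum a_i]$. Start from $\mathcal S=\emptyset$ and treat the levels in order. Before level $k$ we maintain
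$$0\le\lambda-\Lambda(\mathcal S)\le\sum_{i\ge k}a_i .$$
If $\lambda-\Lambda(\mathcal S)\le\sum_{i>k}a_i$, do nothing. Otherwise add to $\mathcal S$ a switch of level $k$ whose $\lambda_0$ is within $\mu_k/2$ of $\Lambda(\mathcal S)$. Lemma 4(b) and the second inequality in (2) preserve the invariant. The first inequality in (2) and Lemma 4(a) show that every value obtained is an eigenvalue. These values converge to $\lambda$, so $\lambda\in\sigma_p(\Omega)$.

In Parts 1 and 2, Lemma 3 places the eigenvalues below $(1+\varepsilon_0)\lambda_1$ when $j_0$ is large.

**Part 3.** Let $\Omega$ be as in Part 2, with $[L,\vartheta^{-p}L]\subset\sigma_p(\Omega)$, $\vartheta<1$ and $L\le(1+\varepsilon_0)\lambda_1$. Disjoint translates of the sets $\vartheta^i\Omega$, $i\ge0$, fit in a bounded set. Their union has first eigenvalue $\lambda_1(\Omega)$, and by scaling its spectrum contains $[L,\infty)$. ∎

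## 4. Proof of Proposition 2

Rescale by $x\mapsto(x-(y',0))/r$ and $v\mapsto v/r$. The site becomes $y=(0,1/r)$, and $h=x_n-1/r$. Energies are divided by $r^n$. The numbers $\lambda,\lambda_0$ become $\theta=\lambda r^p$ and $\theta_0=\lambda_0r^p$, with $|\theta-\theta_0|\le d^4$. Put
$$t=\theta_0^{1/|p-2|},\qquad P=\max(p,2).$$
All $o(\cdot)$ terms refer to $r\to0$ and are uniform in the other data.

### 4.1. A forced problem with two wells

Let $\varrho=|x-3e_1|$ and $Q=\{\varrho<2\}$. We define a profile $v_0$ on $Q$ and a functional $J$ on a space $X$, depending on a small constant $b>0$.

* If $p>2$, let $v_0=\min(1,2-\varrho)$, $Q_0=\{\varrho<1\}$, $X=W_0^{1,p}(Q_0)$, and
$$J(\psi)=\int\Big(|\nabla\psi|^p-\tfrac{p(p-1)}2\psi^2+b\psi\Big).$$
* If $p<2$, let $v_0=\operatorname{dist}(2-\varrho,t^2\mathbb Z)$, $Q_0=Q$, $X=W_0^{1,2}(Q)$, and
$$J(\psi)=\int\Big(\tfrac p2\big(|\nabla\psi|^2+(p-2)(\partial_\varrho\psi)^2\big)-|\psi|^p+b\psi\Big).$$

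In both cases $J$ is coercive. Let $J_*,J_+,J_0$ be its minima with no constraint, with $\int\psi\ge0$, and with $\int\psi=0$.

For $b=0$ the minimum is negative. If $\psi$ is a minimiser, so is $|\psi|$, and the strong minimum principle shows that $\psi$ has a strict sign. Thus $J_*=J_+<J_0$ when $b=0$. A small $b>0$ strictly lowers $J_*$, raises $J_+$ by an amount in $[0,Cb]$, and leaves $J_0$ unchanged. Fix $b$ so that
$$J_*<J_+<J_0.\tag{3}$$

For $\varphi\in W_0^{1,p}(Q)$ define
$$\langle f_0,\varphi\rangle=\int_Q\Big(A(\nabla v_0)\cdot\nabla\varphi-\theta_0A(v_0)\varphi-\tfrac bp t^{P-1}\varphi\Big),$$
$$\mathcal F(\varphi)=\int_Q(|\nabla\varphi|^p-\theta_0|\varphi|^p)-p\langle f_0,\varphi\rangle .$$
For $G\subset Q$ put
$$J_r(\psi;G)=t^{-P}\Big(\int_G\Phi(\nabla v_0,t\nabla\psi)-\theta_0\int_Q\Phi(v_0,t\psi)\Big)+b\int_Q\psi .$$
Then
$$\mathcal F(v_0+t\psi)=\mathcal F(v_0)+t^PJ_r(\psi;Q).\tag{4}$$

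**Lemma 5.** *(a) If $\psi\in C_c^\infty(Q_0)$, then $J_r(\psi;Q)\to J(\psi)$.*

*(b) Suppose $|Q\setminus G_r|\to0$, and $\psi_r\in W_0^{1,p}(Q)$ satisfy*
$$\|\nabla\psi_r\|_{L^p(Q)}\le C\|\nabla\psi_r\|_{L^p(G_r)},\qquad J_r(\psi_r;G_r)\le C+\|t\nabla\psi_r\|_p^p .$$
*Then along a subsequence $\psi_r\to\psi\in X$ in $L^p$, and $J(\psi)\le\liminf J_r(\psi_r;G_r)$.*

*Proof.* Consider first the term $t^{-P}\theta_0\Phi(v_0,t\psi)$. If $p>2$, it is at most $C(\psi^2+t^{p-2}|\psi|^p)$ and tends to $\frac{p(p-1)}2v_0^{p-2}\psi^2$. If $p<2$, it equals $\Phi(v_0/t,\psi)\le C|\psi|^p$ and tends to $|\psi|^p$. So its integral converges along sequences that converge in $L^p$. Taylor's formula for the gradient term now gives (a).

For (b), put $Y=\|\nabla\psi_r\|_{L^p(G_r)}$.

Let $p>2$. The gradient term is at least $cY^p$, so $Y$ is bounded. Pass to a weak limit $\psi$. Then also $1_{G_r}\nabla\psi_r\rightharpoonup\nabla\psi$. On $Q_0$ the gradient integrand equals $|\nabla\psi_r|^p$. Outside $Q_0$ it is at least $ct^{2-p}|\nabla\psi_r|^2$, which forces $\psi=0$ there. Lower semicontinuity completes this case.

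Let $p<2$. Since $|\nabla v_0|=1$, Hölder's inequality bounds the gradient term below by $cY^2(1+tY)^{p-2}$. The other terms are $O(1+Y^p)$, so $Y$ is bounded. Pass to a weak limit $\psi$. The sets $\tilde G_r=G_r\cap\{|\nabla\psi_r|\le t^{-1/2}\}$ satisfy $|Q\setminus\tilde G_r|\to0$. On them, the gradient integrand is $1+o(1)$ times the positive definite quadratic form in $J$. Hence $1_{\tilde G_r}\nabla\psi_r\rightharpoonup\nabla\psi$ in $L^2$, and lower semicontinuity applies again. ∎

### 4.2. The geometry

Put
$$N=t^{-3-(P+1)p'},\qquad\kappa=\min\Big\{\frac{p-1}{2p},\frac1{p-1}\Big\}.$$
Since $t\asymp r^{p/|p-2|}$, we can fix $K>6p$, depending only on $p$, such that
$$Ns^\kappa=o(t^P).\tag{5}$$
Define $\rho$ by $\rho^{\,n-(p+1)/2}=s^n$. Direct computation gives $d\ll\rho\ll s$ and
$$d^{n-1-p}=s^{n+1},\quad\rho^n\le s^{n+1},\quad\rho^{n-1}\le s^{n+\kappa},\quad s^n\rho^{p-n}\le s^{p\kappa},\quad(d/\rho)^{n-1}\le s.\tag{6}$$

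The field $A(\nabla v_0)$ is bounded by $1$ and has total variation $O(t^{-2})$. Mollifying it at scale $t^{2+(P+1)p'}$ gives a function $f$ with
$$\|f\|_\infty\le N,\qquad\|f-f_0\|_{W^{-1,p'}(Q)}=o(t^P).$$
Let $C_i$ be the closed cubes of the grid $s\mathbb Z^n$ contained in $Q$. There are $O(s^{-n})$ of them. Put $F_i=\int_{C_i}f$, and discard the indices with $F_i=0$. After changing $f$ on two cubes, we may assume that both signs occur.

Choose $z_i$ in the middle half of $C_i$ so that the projections $z_i'$ are $5\rho$-separated. This can be done greedily, since each vertical stack has $O(1/s)$ cubes and $\rho^{n-1}/s\ll s^{n-1}$. Let $B_i=B_\rho(z_i)$.

If $F_i>0$, define the *tube*
$$T_i=\{|x'-z_i'|<d,\ (z_i)_n<x_n\le3\}.$$
If $F_i<0$, use instead the tube running down from $z_i$ to height $-3$. The *wall* of a tube is its closed lateral surface. With $\varepsilon=\delta^{2/\beta}$, define the *hub*
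$$\mathcal H=\{3<x_n\le1/r,\ |x'|<\min(6,\ \varepsilon+1/r-x_n)\}.$$
Its top is a disc of radius $\varepsilon$, the *window*.

Remove the walls from $B_1^+(y)\cup\mathcal H\cup Q\cup\bigcup T_i$, and let $\Sigma_0$ be the union of the result with its $\iota$-image. It is open and connected. Each tube leads from a hub to an open mouth inside $Q$ or $\iota Q$.

Let $U$ consist of $B_\delta^+(y)$, the hub $\mathcal H$, and all tubes attached to $\mathcal H$ together with their balls, with the walls removed. These tubes are $T_i$ for $F_i>0$ and $\iota T_i$ for $F_i<0$. The sets $U$ and $\iota U$ are disjoint.

We temporarily add an $\iota$-invariant potential $V$. It vanishes outside $U\cup\iota U$. It equals $1+\theta_0+w_i$ on the *plug* $T_i\cap\{2<|x_n|<3\}$ and on its mirror image, and $1+\theta_0$ on the rest of $U\cup\iota U$. The numbers $w_i\ge0$ are chosen in Lemma 6. Until the last step, the energy is
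$$I(v)=\int\big(|\nabla v|^p+(V-\theta)|v|^p\big).$$

Let $G=Q\setminus\bigcup\overline B_i$, and let $G'$ be $Q$ minus the cylinders $\{|x'-z_i'|\le2\rho\}$. By (6), $|Q\setminus G|\le Cs$ and $|Q\setminus G'|\le Cs^\kappa$. Put $\ell(v)=\int_{G'}\omega v$, where $\omega=1$ on $Q_0$. If $p>2$, let $\omega$ on $Q\setminus Q_0$ be the constant for which $\int_Q\omega v_0=0$. In both cases
$$\ell(v_0)=o(t).\tag{7}$$

### 4.3. Tuning the tubes

Let $g$ be Lipschitz on $S_\delta(y)$ with
$$|g-h|\le d^4h.\tag{8}$$
Let $H$ solve $-\Delta_pH+(V-\theta)A(H)=0$ in $U$, with $H=g$ on $S_\delta(y)$ and $H=0$ on the rest of $\partial U$. Then $0<H<1$. Extend $H$ evenly to $\iota U$. Define the flux measures
$$\nu_i=|\nabla H|^{p-1}dS\quad\text{on }\partial B_i\setminus\overline T_i,$$
and let $|\nu_i|$ denote their masses. Write $H_0,\nu_i^0$ in the case $g=h$, $\theta=\theta_0$.

Let $0\le\eta\le1$ be a cutoff that vanishes within distance $2d$ of the axis segments of the tubes, equals $1$ beyond distance $3d$, and has $|\nabla\eta|\le C/d$. Each tube contributes at most $Cs^{n+1}$ to $\int|\nabla\eta|^p$.

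For Lipschitz $\varphi$ vanishing near $\overline T_i$, Green's formula reads
$$\int_{B_i}\big(A(\nabla H)\cdot\nabla\varphi+(V-\theta)H^{p-1}\varphi\big)=-\int\varphi\,d\nu_i.\tag{9}$$
For $m>0$ put $\chi=(\eta-H/m)^+$ on $B_i$. Take $\varphi=m\chi$ in (9), and use Young's inequality and (6). This gives
$$m^{-p}\int_{B_i\cap\{\chi>0\}}|\nabla H|^p+\int_{B_i}|\nabla\chi|^p\le C\big(m^{1-p}|\nu_i|+s^{n+1}\big).\tag{10}$$

Define $\alpha$ by $\gamma=r^nt^P\alpha^p$. Then $e^{-d^{-3}}\le\alpha\le e^{-d^{-2}/(2p)}$.

**Lemma 6.** *The $w_i$ can be chosen so that, for all $g$ satisfying (8) and all $\theta$ with $|\theta-\theta_0|\le d^4$,*
$$\alpha^{1-p}\frac{d\nu_i}{dS}\le CNs^n\rho^{1-n},\qquad\big|\alpha^{1-p}|\nu_i|-|F_i|\big|\le CNs^{n+\kappa}.$$

*Proof. Step 1: exact tuning for $H_0$.* By (T2) and Harnack's inequality, $H_0(y+\frac\delta2e_n)\ge c\delta$. Suppose $w_i=0$. A Harnack chain of $O(1/d)$ balls runs from this point through the window, the hub and the $i$-th tube into its ball, avoiding all other plugs. With Hopf's barrier it gives
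$$|\nu_i^0|\ge e^{-C/d}>\alpha^{p-1}|F_i|,$$
whatever the other plug values are.

The energy of $H_0$ is bounded independently of the plug values, since $h^+$ is a competitor. So, as $w_i\to\infty$, $H_0\to0$ in $L^p$ on the $i$-th plug. By (T1), $H_0\to0$ uniformly on the middle cross-section of the plug, and hence beyond it. A radial barrier gives $|\nu_i^0|\to0$, uniformly in the other plug values.

The fluxes depend continuously on the plug values, by strict convexity, (T2) and the same barrier. The Poincaré–Miranda theorem therefore gives values $w_i$ such that
$$|\nu_i^0|=\alpha^{p-1}|F_i|\quad\text{for all }i.$$

*Step 2: an upper bound.* Put $Z=\alpha(Ns^n\rho^{p-n})^{1/(p-1)}$ and $R_i=B_i\setminus(\overline B_{\rho/2}(z_i)\cup\overline T_i)$. We claim that $H_0\le CZ$ on $R_i$.

Let $x_*$ be the point at distance $\rho/2$ from $z_i$ in the direction opposite to the tube. Let $m=\inf_{B_{\rho/8}(x_*)}H_0$. The function $\eta-\chi=\min(\eta,H_0/m)$ equals $1$ on this ball and vanishes on $\partial B_i$. So (10) gives
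$$c\rho^{n-p}\le m^{1-p}|\nu_i^0|+s^{n+1}.$$
By (6), $m\le CZ$.

At points outside the tube with $\rho/4<|x-z_i|<3\rho/4$, a Harnack chain moving away from the tube gives $H_0(x)\le C(\rho/\operatorname{dist}(x,T_i))^CZ$. Extend $H_0$ from these points by zero into the tube. The extension is a subsolution on the spherical shell. For a small fixed $\tau>0$, its $L^\tau$ mean is at most $CZ$. By (T1), $H_0\le CZ$ on $\partial B_{\rho/2}(z_i)\setminus T_i$. The maximum principle proves the claim.

*Step 3: comparison of $H$ and $H_0$.* On $U$ we have $V-\theta_0\ge1$, so $(V-\theta)/(V-\theta_0)=1+O(d^4)$. If $u>0$ solves $-\Delta_pu+Wu^{p-1}=0$ and $\varsigma>0$, then $u^{1+\varsigma}$ is a subsolution for the coefficient $(1+\varsigma)^{p-1}W$. With $\varsigma=Cd^4$, comparison gives
$$(1-d^4)H_0^{1+\varsigma}\le H,\qquad H^{1+\varsigma}\le(1+d^4)H_0 .$$
Since $\varsigma\log(1/Z)\le Cd$, we first get $H\le CZ$ on $R_i$. Using $x-x^{1+\varsigma}\le\varsigma x\log(1/x)$ for $0<x\le1$, we then get $|H-H_0|\le CdZ$ on $R_i$. A radial $p$-harmonic barrier gives $|\nabla H|\le CZ/\rho$ on $\partial B_i\setminus\overline T_i$. This is the first assertion of the lemma.

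*Step 4: comparison of fluxes.* Rescale $B_i$ to the unit ball and divide both functions by $Z$. The unit of flux is then $Z^{p-1}\rho^{n-p}=\alpha^{p-1}Ns^n$. On the rescaled $R_i$, the two functions are bounded, differ by $O(s)$, and have $p$-Laplacians $O(s)$. They vanish on the outer sphere and on the wall.

Caccioppoli's inequality bounds their energies on $R_i\cap\{|x|>5/8\}$. Test the difference of the equations with $H-H_0$ times a radial cutoff. This gives
$$\int_{R_i\cap\{|x|>3/4\}}\big(A(\nabla H)-A(\nabla H_0)\big)\cdot\nabla(H-H_0)\le Cs .$$
By the standard monotonicity inequalities, on this set
$$\|A(\nabla H)-A(\nabla H_0)\|_{p'}\le Cs^{\min(1/2,1/p')}\le Cs^\kappa.$$
Apply (9) to both functions, with $\varphi$ equal to $\eta$ times a radial cutoff that is $1$ on the outer sphere and $0$ for $|x|\le3/4$. Here $\|\nabla\varphi\|_p\le C$, because $p<n-1$. We obtain $|\int\eta\,d(\nu_i-\nu_i^0)|\le Cs^\kappa$. The part of the sphere where $\eta\ne1$ has area $O(s)$ by (6), and both densities are bounded. The second assertion follows. ∎

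### 4.4. The inner problem

Let $\Sigma_{\rm in}$ be $\Sigma_0$ with its two half-balls of radius $1$ replaced by those of radius $\delta$. For $g$ satisfying (8), let $E_*,E_+,E_0$ be the three minima of $I$ on $\Sigma_{\rm in}$, defined as in Proposition 2(b).

**Lemma 7.** *We have*
$$E_+-E_*=2\alpha^pt^P(J_+-J_*+o(1)),\qquad E_0-E_+=2\alpha^pt^P(J_0-J_++o(1)).$$

*Proof.* Divide all functions, including $H$, by $\alpha$. The factors $\alpha^{1-p}$ then disappear from Lemma 6. Put $\nu=\sum\operatorname{sgn}(F_i)\nu_i$. Let $\hat H$ equal $H$ on $U$, $-H$ on $\iota U$, and $0$ elsewhere.

The competitors are $v=\hat H+u$ with $u\in W_0^{1,p}(\Sigma_{\rm in})$ odd. Let $u^\circ\in W^{1,p}(G)$ equal $u$ outside the tubes and $0$ inside them. Green's formula on $U$ and oddness give the exact identity
$$\mathcal E(u):=\frac{I(v)-I(\hat H)}2=\int_U\big(\Phi(\nabla H,\nabla u)+(V-\theta)\Phi(H,u)\big)+\int_G\big(|\nabla u^\circ|^p-\theta|u^\circ|^p\big)-p\int u^\circ d\nu.\tag{11}$$
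It holds first for compactly supported smooth $u$, and then by density. The first integral is nonnegative.

*The source term.* Let $\varphi\in W_0^{1,p}(Q)$, and let $\varphi_i$ be its mean on $C_i$. By Lemma 6, the trace inequality on $B_i$, and the Sobolev–Poincaré inequality on $C_i$,
$$\int|\varphi-\varphi_i|\,d\nu_i\le CNs^n\rho^{1-n/p}\|\nabla\varphi\|_{L^p(C_i)}.$$
By Hölder's inequality and (6), the sum over $i$ is at most
$$CN(s^n\rho^{p-n})^{1/p}\|\nabla\varphi\|_p\le CNs^\kappa\|\nabla\varphi\|_p.$$
The same bound holds for $\sum\big||\nu_i|-|F_i|\big||\varphi_i|$, by Lemma 6. It also holds for $|\sum F_i\varphi_i-\int f\varphi|$, by Poincaré's inequality and because the grid cubes in $Q$ miss a set of measure $O(s)$. By (5),
$$\Big|\int\varphi\,d\nu-\langle f_0,\varphi\rangle\Big|\le o(t^P)\|\nabla\varphi\|_p.\tag{12}$$

*Upper bound.* Fix $\psi\in C_c^\infty(Q_0)$. The functions $\varphi=v_0+t\psi$ are uniformly Lipschitz. Modify $\varphi$ inside each $B_{2\rho}(z_i)$ to get a uniformly Lipschitz $\tilde\varphi$ equal to $\varphi(z_i)$ on $B_i$. Take $m=s^{-1/(p-1)}$ in (10). Put $u=\eta\tilde\varphi$ on $G$ and $u=\varphi(z_i)\chi$ on $B_i$. Extend $u$ oddly to $\iota Q$ and by zero elsewhere.

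The right side of (10) is $O(Ns^{n+1})$. If $p<2$, each ball therefore contributes $O(Ns^{n+1})$ to the first integral in (11). If $p>2$, use Hölder's inequality and the bound $H<m$ on $\{\chi>0\}$. The contribution is then $O(m^{p-2}Ns^{n+1})=O(Ns^{n+1/(p-1)})$. In both cases the total is $O(Ns^\kappa)$.

The second integral in (11) differs from $\int_Q(|\nabla\varphi|^p-\theta_0|\varphi|^p)$ by $O(s)$. Indeed, $\varphi$ was changed on a set of measure $O(s)$, and $\int|\nabla\eta|^p=O(s)$. By Lemma 6 and (6),
$$\int u^\circ d\nu=\sum F_i\varphi(z_i)+O(Ns^\kappa)=\langle f_0,\varphi\rangle+o(t^P).$$
Using (4), (7) and Lemma 5(a), we conclude that
$$\mathcal E(u)=\mathcal F(v_0)+t^P(J(\psi)+o(1)),\qquad t^{-1}\ell(v)\to\int\psi.\tag{13}$$
To meet a constraint exactly, add to $\psi$ an $o(1)$ multiple of a fixed test function with nonzero integral. By density of $C_c^\infty(Q_0)$ in $X$, for each $\bullet\in\{*,+,0\}$ the corresponding minimum of $\mathcal E$ is at most $\mathcal F(v_0)+t^P(J_\bullet+o(1))$.

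*Lower bound.* Let $u$ be a minimiser for one of the three problems. Extend $\psi_r=(u^\circ-v_0)/t$ from $G$ into each $B_i$, using the annulus $B_{2\rho}(z_i)\setminus B_i$. This gives $\psi_r\in W_0^{1,p}(Q)$ with $\|\nabla\psi_r\|_{L^p(Q)}\le C\|\nabla\psi_r\|_{L^p(G)}$. Put $\varphi=v_0+t\psi_r$. By (11),
$$\mathcal E(u)\ge\int_G|\nabla\varphi|^p-\theta\int_Q|\varphi|^p-p\int\varphi\,d\nu .$$
On the other hand, (4) gives
$$\mathcal F(v_0)+t^PJ_r(\psi_r;G)=\int_G|\nabla\varphi|^p-\theta_0\int_Q|\varphi|^p-p\langle f_0,\varphi\rangle+\int_{Q\setminus G}\big(|\nabla v_0|^p+ptA(\nabla v_0)\cdot\nabla\psi_r\big).$$
Compare the two, using (12), $|Q\setminus G|\le Cs$ and $|\theta-\theta_0|\le d^4$. We get
$$t^{-P}\big(\mathcal E(u)-\mathcal F(v_0)\big)\ge J_r(\psi_r;G)-o(1)\big(1+\|t\nabla\psi_r\|_p^p\big).$$
The left side is bounded above, so Lemma 5(b) applies along any sequence $r\to0$. On $G'$ we have $v=v_0+t\psi_r$, so by (7) the limit $\psi$ satisfies the corresponding constraint on $\int\psi$. Thus each minimum of $\mathcal E$ equals $\mathcal F(v_0)+t^P(J_\bullet+o(1))$. Subtracting and restoring the factor $2\alpha^p$ proves the lemma. ∎

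### 4.5. General boundary data and removal of the potential

Let $g$ be given on $S_1(y)$, vanishing on the equator, with $g\ge rh$ and $\operatorname{Lip}g\le r^{-2}$. Let $\tilde e_*,\tilde e_+,\tilde e_0$ be the three minima of $I$ on $\Sigma_0$. Let $v$ be a minimiser for any of them. We claim that
$$|v-ah|\le d^4ah\ \text{ on }S_\delta(y),\qquad\text{for some }a\in[cr,Cr^{-2}].\tag{14}$$

A competitor supported near the two half-spheres shows that $\|v\|_{W^{1,p}}\le Cr^{-2}$. The function $v$ solves $-\Delta_pv+(V-\theta)A(v)=0$ in $\Sigma_0\cap\{x_n>3\}$. By (T1), $|v|\le Cr^{-2}$ in $\Sigma_0\cap B_1(y)$. By (T3) and the choice of $\varepsilon$, $|v|\le Cr^{-2}\delta^2$ on the window.

Since $\theta$ is small, the maximum principle gives $m_1:=\sup_{B_1^+(y)}v^-\le Cr^{-2}\delta^2$. As in Lemma 3, $v+2m_1$ is a supersolution of $-\Delta_pu+2A(u)=0$ in $B_1^+(y)$. Compare it with $cr(e^{Mh}-1)$, where $(p-1)M^p=2$. This gives
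$$v\ge crh-Cr^{-2}\delta^2\quad\text{in }B_1^+(y).\tag{15}$$

Let $\tilde v$ solve $-\Delta_p\tilde v=(\theta-V)A(v)$ in $B_1^+(y)$, with data $g$ on the half-sphere and $0$ on the flat part. The right-hand sides for $v$ and $\tilde v$ agree, so $|v-\tilde v|\le Cr^{-2}\delta^2$. Put $a=\partial_n\tilde v(y)$. By (T2), $|a|\le Cr^{-2}$ and
$$|v-ah|\le Cr^{-2}\delta^{1+\beta}\quad\text{in }B_{2\delta}^+(y).$$
Together with (15), this gives $a\ge cr$.

Now apply (T2) to $v$ at scale $\delta$ on $B_{2\delta}^+(y)\setminus B_{\delta/2}(y)$, where $v$ vanishes on the flat part. Interpolating with the last bound gives $|\nabla v-ae_n|\le Cr^{-2}\delta^{c}$ on $S_\delta(y)$. Integrate along meridians from the equator. This proves (14), since $\delta=e^{-1/d}$ is smaller than every power of $r$.

By (14), the trace of $v/a$ satisfies (8). The restriction of $v$ to $\Sigma_{\rm in}$ minimises the inner problem with the same constraint, and we may replace it by an inner minimiser for a different constraint. Make the replacements $*\to+$, $+\to*$ and $0\to+$. Lemma 7 and (3) give, in the original units,
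$$cr^p\gamma\le\tilde e_+-\tilde e_*\le Cr^{-2p}\gamma,\qquad\tilde e_0-\tilde e_+\ge cr^p\gamma.\tag{16}$$

Finally, replace $V$ by a perforation as in (T4), performed in $U$ and mirrored in $\iota U$. As the perforation is refined, each of the three minima converges to the corresponding $\tilde e_\bullet$. The lower bound follows from (T4) and compactness in $L^p$. For the upper bound, approximate a minimiser by odd Lipschitz functions with the same boundary data and the same value of $\ell$, and use the recovery sequences of (T4). They do not change $\ell$, because $G'$ is disjoint from $U\cup\iota U$.

For fixed $r$ this convergence is uniform in $(g,\lambda)$. Indeed, these pairs form a compact set for uniform convergence. Moreover, if $g_m\to g$ uniformly with bounded Lipschitz constants, then $g_m-g$ has an extension to a thin collar of the half-sphere that vanishes on the flat part and tends to $0$ in $W^{1,p}$. So the same argument applies along convergent sequences of data.

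A sufficiently fine perforation therefore preserves (16) up to a factor $2$. Let $\Sigma$ be the perforated set in the original coordinates. It is connected, since only finitely many disjoint closed interior balls were removed. It satisfies (a) by construction, and (b) by (16) for small $r$. This proves Proposition 2 and completes the proof of Theorem 1. ∎

## References

[AB] N. Ansini, A. Braides, *Asymptotic analysis of periodically-perforated nonlinear media*, J. Math. Pures Appl. 81 (2002), 439–451.

[BF] L. Brasco, G. Franzina, *A pathological example in nonlinear spectral theory*, Adv. Nonlinear Anal. 8 (2019), 707–714.

[Bo] V. Bobkov, *Non-Ljusternik–Schnirelman eigenvalues of the pure p-Laplacian exist*, arXiv:2604.01138.

[BR] P. Binding, B. Rynne, *Variational and non-variational eigenvalues of the p-Laplacian*, J. Differential Equations 244 (2008).

[Co] M. Colbrook, *Finiteness and exponential growth of full graph p-spectra*, arXiv:2609.20291.

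[DEM] M. del Pino, M. Elgueta, R. Manásevich, *A homotopic deformation along p of a Leray–Schauder degree result and existence for $(|u'|^{p-2}u')'+f(t,u)=0$*, J. Differential Equations 80 (1989).

[FHTT] J. Fleckinger, J. Hernández, P. Takáč, F. de Thélin, *Uniqueness and positivity for solutions of equations with the p-Laplacian*, in Reaction Diffusion Systems, Dekker, 1998.

[FMZ] N. Fusco, S. Mukherjee, Y. R.-Y. Zhang, *A variational characterisation of the second eigenvalue of the p-Laplacian on quasi open sets*, Proc. London Math. Soc. 119 (2019).

[FNSS] S. Fučík, J. Nečas, J. Souček, V. Souček, *Spectral Analysis of Nonlinear Operators*, Lecture Notes in Math. 346, Springer, 1973.

[Lie] G. Lieberman, *Boundary regularity for solutions of degenerate elliptic equations*, Nonlinear Anal. 12 (1988).

[Lin] P. Lindqvist, *A nonlinear eigenvalue problem*, in Topics in Mathematical Analysis, World Scientific, 2008.

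[To] P. Tolksdorf, *Regularity for a more general class of quasilinear elliptic equations*, J. Differential Equations 51 (1984).

[Tr] N. Trudinger, *On Harnack type inequalities and their application to quasilinear elliptic equations*, Comm. Pure Appl. Math. 20 (1967).

[W] H. Whitney, *A function not constant on a connected set of critical points*, Duke Math. J. 1 (1935).
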